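\documentclass[10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\TP}{\bar\partial}
\newcommand{\nab}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\EE}{\mathcal E}
\newcommand{\bE}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\XX}{\mathcal X}
\newcommand{\NN}{\mathbf N}
\newcommand{\KK}{\mathbf K}
\newcommand{\MM}{\mathbf M}
\newcommand{\BB}{\mathsf B}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ax}{ax}

\begin{document}
\title{\textbf{Optimal Anisotropy along the Magnetic Field in the\\ Free-Boundary Problem of Compressible Ideal MHD}}
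\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 3D free-boundary compressible ideal MHD system under the Rayleigh--Taylor sign condition. The estimates of Lindblad and Zhang propagate $s$ normal derivatives together with $2s$ derivatives in every tangential direction. We show that extra derivatives are needed only along particle paths and magnetic field lines. For each integer $s\ge4$, the isotropic $H^s$ norm together with $m=\lceil 3s/2\rceil$ such derivatives is propagated without loss, and $m$ cannot be lowered. The problem is well-posed, with continuous dependence in the top-order norm, in the closure of smooth data under this energy. The closure contains all compatible $H^m$ data. We also settle the question of standard Sobolev spaces: the problem is well-posed in $H^s$ for fields that vanish on the boundary, and it is ill-posed in $H^s$ at every other smooth datum.
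\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A perfectly conducting isentropic liquid in a moving region $\Omega_t$ obeys
\begin{equation}\label{mhd}
\rho D_tu=B\cdot\nab B-\nab P,\quad D_t\rho+\rho\dive u=0,\quad D_tB=B\cdot\nab u-B\dive u,\quad\dive B=0 .
\end{equation}
Here $D_t=\p_t+u\cdot\nab$, and $P=p(\rho)+\frac12|B|^2$ is the total pressure.

\subsection{Initial and boundary conditions and constraints}
The boundary is carried by the fluid, and on it $P=0$ and $B\cdot n=0$. The last condition and $\dive B=0$ restrict only the data. Initially we require the Rayleigh--Taylor sign condition $-\nab_nP\ge c_0>0$. We work in the setting of \cite{LZ}. The initial domain is $\Omega=\mathbb T^2\times(-1,1)$, with boundary $\Gamma$ and outer normal $N$. The equation of state is the liquid one used there; in particular $p$ is smooth and $p'>0$. Densities take values in compact subsets of the positive interval on which $p$ is given.

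\subsection{History and background}
The boundary is characteristic, and normal derivatives can be lost. At a rigid wall, Ohno and Shirota \cite{OS} showed that the linearized problem is ill-posed in standard Sobolev spaces. The usual remedy is Chen's space $H^m_*$ \cite{Chen}, in which a normal derivative counts as two tangential ones; see \cite{YM,Secchi}.

For the free boundary, Trakhinin and Wang \cite{TW} proved local existence with a loss of regularity. Lindblad and Zhang \cite{LZ} proved a priori estimates without loss in $H^m_*$ for $m\ge8$, and continuous dependence in $H_*^{m-2}$. Their existence theorem for $H^m$ data assumes that the data can be approximated by smooth data that are compatible to infinite order. Wang and Zhang \cite{WZ} found a symmetric form of the vorticity equations that exchanges one spatial derivative for two material derivatives, and Zhang \cite{Zh} applied it to current-vortex sheets. These two papers also work with the ratio $2$.

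Hadamard well-posedness is known for incompressible free-boundary MHD \cite{IPTT,HY}, where \cite{IPTT} uses extra regularity along $B$. It is also known for a gas with physical vacuum and a field decaying at the boundary \cite{Hao}.

\subsection{Reformulation in Lagrangian coordinates and main results}
Let $\eta(t,y)$ be the flow of $u$, with $\eta(0,y)=y$, and let $U=(v,b,Q)=(u,B,P)\circ\eta$. Put $A=[\p\eta]^{-1}$ and $J=\det[\p\eta]$. From now on $\p=\p_y$, while $\nab_i=A^{li}\p_l$, $\dive$, $\curl$ and $\Delta$ are Eulerian. The quantities $\rho$, $\tau=1/\rho$ and $w=\tau b$ are smooth functions of $U$. The derivative along field lines is
\[
X:=w_0\cdot\p,\qquad w_0=b_0/\rho_0 .
\]
It commutes with $\p_t$, it is tangent to $\Gamma$, and its flow preserves $\rho_0\,dy$. Conservation of mass and the frozen-in law \cite[Lemma 1.1]{LZ} say that $\rho J=\rho_0$ and $w=X\eta$. Thus $X=w\cdot\nab$, and the problem reads
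\begin{equation}\label{lag}
\p_t\eta=v,\quad \rho(\p_tv-Xb)+\nab Q=0,\quad \p_tw=Xv,\quad \p_t\log\tau=\dive v,\quad\dive b=0,\quad Q|_\Gamma=0 .
\end{equation}
On $\Gamma$ we have $\nab Q=-a\NN$, where $\NN^i=JA^{3i}N_3$ and $a=-J^{-1}\p_NQ$.

For $4\le k\le\infty$, let $\DD^k$ be the set of $U_0\in H^k(\Omega)$ such that $\dive b_0=0$, $b_0^3|_\Gamma=0$, the sign condition holds, and
\[
Q_{(j)}:=\p_t^jQ|_{t=0}=0\quad\text{on }\Gamma\quad\text{for }j<k .
\]
Time derivatives at $t=0$ are computed from \eqref{lag}. A \emph{word} and its \emph{weight} are
\[
D=\p^\alpha\p_t^iX^j,\qquad \wt D=\tfrac32|\alpha|+i+j .
\]
Fix an integer $s\ge4$ and put $m=\lceil3s/2\rceil$. Let $\mathcal T$ be the set of words with $\alpha_3=0$ and $m-1<\wt D\le m$. The energy is
\begin{equation}\label{energy}
\EE_s=\sum_{\wt D\le m}\|DU\|_0^2+\|\eta-y\|_s^2+\sum_{D\in\mathcal T}|\NN\cdot D\eta|_0^2 .
\end{equation}
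We write $\bE_s$ for the vector of all the functions whose $L^2$ norms appear here, so that $\EE_s=\|\bE_s\|^2$. The interior part of the energy does not distinguish normal from tangential derivatives.

\begin{thm}[A priori estimates]\label{thmA}
There are $T_1,C_1>0$, depending only on $s$, $c_0$, a bound for $\EE_s(0)$ and a compact interval containing the values of $\rho_0$, with the following property. Every smooth solution of \eqref{lag} on $[0,T]$, $T\le T_1$, satisfies
\[
\sup_{[0,T]}\EE_s\le C_1,\qquad J\ge\tfrac12,\qquad-\p_NQ\ge c_0/2 .
\]
Moreover, all derivatives of a smooth solution are bounded on any bounded time interval on which $\EE_4$ is bounded, $J$ and $-\p_NQ$ have positive lower bounds, and $\rho$ stays in a compact set.
\end{thm}

Let $\XX^s$ be the set of those $U_0\in\DD^s$ that are $H^s$ limits of data $U_0^n\in\DD^\infty$ for which $\bE_s^n(0)$ converges. We will see that the limit $\bE_s(0)$ depends only on $U_0$. The distance between these limits defines the metric of $\XX^s$.

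\begin{thm}[Local well-posedness]\label{thmB}
For $U_0\in\XX^s$, problem \eqref{lag} has a unique solution $(\eta,U)\in C([0,T];H^s)$, where $T>0$ depends only on the quantities listed in Theorem \ref{thmA}. We have $\bE_s\in C([0,T];L^2)$, and the map $U_0\mapsto\bE_s$ is continuous from $\XX^s$ to this space. Finally, $\DD^m\subset\XX^s$, and the inclusion is continuous for the $H^m$ topology.
\end{thm}

\begin{thm}[Standard Sobolev spaces and optimality]\label{thmC}
Let $s\ge4$ be an integer.
\begin{enumerate}
\item[(i)] On the set of $U_0\in\DD^s$ with $b_0|_\Gamma=0$, the problem is locally well-posed in $H^s$. That is, there is a unique solution $(\eta,U)\in C([0,T];H^s)$, with $T$ locally uniform, and it depends continuously in this space on $U_0\in H^s$.
\item[(ii)] Let $\bar U_0\in\DD^\infty$ with $\bar b_0|_\Gamma\not\equiv0$, and let $r<\frac32s-\frac14$. There is a sequence in $\DD^\infty$ tending to $\bar U_0$ in $H^r$ such that, for every $T>0$, no subsequence of the corresponding solutions $U$ exists on $[0,T]$ and is bounded in $L^\infty(0,T;H^s)$.
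\end{enumerate}
\end{thm}

Since $m-1<\frac32s-\frac14$, part (ii) shows that no norm of the data involving at most $m-1$ derivatives, in whatever directions, can replace $\EE_s(0)$ in Theorem \ref{thmA}.

\begin{rmk}[Comparison with \cite{LZ}]
To propagate $H^4$ we use six derivatives in the two directions $\p_t$ and $X$, in place of eight in all tangential directions. In addition, Lemma \ref{dense} shows that the approximation hypothesis in \cite[Theorem 1.6]{LZ} is always satisfied, so that theorem holds unconditionally.
\end{rmk}

\begin{rmk}[The size of $\XX^s$]
The class contains data that are no smoother than $H^s$. Indeed, take $U_0\in\DD^\infty$ depending only on $y_3$ and add $(f(y_3),0,0)$ to $v_0$. For smooth $f$ this adds $(tf,0,0)$ to $\eta$ and leaves $b$ and $Q$ unchanged. Hence every $f\in H^s$ gives an element of $\XX^s$. We do not prove that $\XX^s$ contains every compatible datum for which the formal expression \eqref{energy} is finite.
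\end{rmk}

\paragraph*{Organization of the paper.} Section \ref{s2} explains the method and Section \ref{s3} sets up the calculus. Theorem \ref{thmA} is proved in Sections \ref{s4}--\ref{s6}, Theorem \ref{thmB} in Section \ref{s7}, and Theorem \ref{thmC} in Section \ref{s8}. Smooth data are constructed in the appendix.

\paragraph*{List of notations.} $\|\cdot\|_k$ and $|\cdot|_k$ are the norms of $H^k(\Omega)$ and $H^k(\Gamma)$. We write $y'=(y_1,y_2)$ and $\TP=(\p_1,\p_2)$. The \emph{letters} of a word are its first-order factors, and repeated letters are counted separately. $Z$ stands for $\p_t$ or $X$, so $Z\eta$ is $v$ or $w$, and $Z^\beta=\p_t^{\beta_0}X^{\beta_1}$. The word $D^Z$ is $D$ with one letter $Z$ deleted, and $\sum_Z$ runs over all such letters of $D$.

\section{Strategy of the proof}\label{s2}
\subsection{Choice of the function spaces}
At a constant state with field along $x_1$, magnetosonic waves of frequency $\omega$ and wave vector $k$ satisfy
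\[
(c_s^2+c_A^2)(\omega^2-c_T^2k_1^2)\,|k|^2=\omega^4 .
\]
Here $c_s$, $c_A$ and $c_T$ are the sound, Alfv\'en and cusp speeds \cite{GKP}. A boundary oscillation with $\omega=c_Tk_1+O(1)$ therefore produces $|k_3|\sim|k_1|^{3/2}$. Only the frequencies in time and along the field enter this relation, which suggests the weights in \eqref{energy}.

\subsection{Tangential and normal derivatives}
Tangential words are treated by the good unknown of Alinhac \cite{Al}, with a correction of the kind introduced in \cite{LZ}. For the other words we start from the vorticity system of \cite{WZ}. Its source is $w\times\p_t^2v$, and this gives the ratio $2$.

The new step is to differentiate that system once more and to keep only three contractions with $e=w/|w|$. In these contractions the extra derivative reaches the source only as $X$ or as a divergence, and both have weight $1$. The three contractions determine $\curl\curl v$ and $\curl\curl b$. Thus two spatial derivatives cost three letters $Z$. The field $e$ is singular at the zeros of $b$, but we differentiate it only by $\p_t$ and $X$, and these derivatives are bounded.

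\section{Preliminary lemmas}\label{s3}
Until Section \ref{s6} we fix a smooth solution on $[t_0,t_1]$, with $t_1-t_0\le1$. Put
\[
M_s=1+\EE_s^{1/2}+\|w_0\|_s,\qquad \bar M=\sup_{[t_0,t_1]}M_s,\qquad s_0=s\ \text{ if }s\le5,\qquad s_0=s-2\ \text{ if }s\ge6 .
\]
Let $K$ bound $\|(\p\eta,U)\|_{W^{1,\infty}}$, $1/J$ and $1/a$, and let it also fix a compact range for $\rho$. Constants $C_0$ depend on $K$ and $M_{s_0}(t_0)$. Constants $C$ depend on $K$ and $\sup M_{s_0}$. A quantity is \emph{controlled} if its norm ($L^2$ unless another is named) is bounded on $[t_0,t_1]$ by
\[
C_0M_s(t_0)+C(t_1-t_0)^{1/4}\bar M .
\]

\subsection{Products and commutators}
A \emph{block} is a component of $DU$ with $\wt D\le m$, or of $\p^\gamma\eta$ or $\p^\gamma w_0$ with $1\le|\gamma|\le s$. Its \emph{index} is $\nu=s-\lfloor\frac23(m-\wt D)\rfloor$ in the first case and $\nu=|\gamma|$ in the second. So its $H^{s-\nu}$ norm is $\lesssim M_s$, and the index does not change when $s$ is replaced by $s-2$. Its \emph{excess} is $(\nu-1)_+$.

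Let $\RR$ be the class of finite sums of products $c(U,\p\eta,w_0)g_1\cdots g_n$, where $c$ is smooth and the $g_i$ are blocks of total excess at most $s$. We say that $F$ is \emph{of lower order} if $F\in\RR$ and $\p_tF\in\RR$.

\begin{lem}\label{prod}
If $F\in\RR$, then $\|F\|_0\le CM_s$. For two solutions with bounded $K$ and $M_s$, the corresponding expressions satisfy $\|F-F'\|_0\lesssim\|\bE_s-\bE_s'\|+\|w_0-w_0'\|_s$. Terms of lower order are controlled.
\end{lem}
\begin{proof}
Order the indices so that $\nu_1\ge\nu_2\ge\cdots$. If $\nu_2\le2$, put $g_1$ in $L^2$ and the other factors in $H^{s_0-2}\subset L^\infty$. Otherwise $3\le\nu_1\le s-1$. If $\nu_1=s-1$, then $\nu_2=3$ and the other indices are at most $1$, so we use $\|g_1g_2\|_0\lesssim\|g_1\|_1\|g_2\|_1$. If $\nu_1\le s-2$, then $\|g_1\|_{L^\infty}\lesssim M_s$. For $s\le5$ this bound applies to every factor. For $s\ge6$ the product $g_2\cdots g_n$ belongs to the class $\RR$ for $s-2$, and we use induction. The estimates are multilinear, which gives the second claim. The third follows by integration in time.
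\end{proof}

Every letter $L$ satisfies $L\nab_if=\nab_iLf-\nab_iL\eta^j\,\nab_jf$. By induction,
\begin{equation}\label{comm}
[D,\nab_i]f=\sum(-1)^r\,\nab_iD_1\eta^{j_1}\,\nab_{j_1}D_2\eta^{j_2}\cdots\nab_{j_{r-1}}D_r\eta^{j_r}\,\nab_{j_r}D_0f .
\end{equation}
The sum runs over $r\ge1$ and all ways of distributing the letters of $D$ among words $D_0,\dots,D_r$, of which only $D_0$ may be empty. If $D_i$ contains a letter $Z$, then $D_i\eta$ is a word of weight $\wt{D_i}-1$ applied to $v$ or to $w=w(U)$.

\begin{lem}\label{count}
Let $n\in\{1,2\}$, and let $P$ be a smooth function of $U$ multiplied by at most $n$ factors $\nab U$ or $ZU$. Suppose $\wt D+n\le m+1$, and expand $DP$ and $[X,D]P$ by the Leibniz and chain rules and \eqref{comm}. Then each term whose factors are all blocks lies in $\RR$. A term of $DP$ is of lower order if, in addition, $\wt D+n\le m$ and its factors $D'U$ all have $\wt{D'}\le m-1$.
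\end{lem}
\begin{proof}
Put $\epsilon=\frac23m-s\in\{0,\frac13\}$. The block $D'U$ has $\nu\le\frac23\wt{D'}+\frac23-\epsilon$. Hence a factor $D'U$ or $\p D'\eta$ has total excess at most $\frac23\wt{D'}$, and a factor $\p D'U$ or $D'ZU$ has excess at most $\frac23\wt{D'}+\frac23-\epsilon$. At most $n$ factors of the second kind occur. The total excess is therefore an integer not exceeding $\frac23(\wt D+n)-\epsilon\le s+\frac23$.

The commutator $[X,D]P$ is a sum of terms $\p^\gamma w_0\,D'P$ with $\wt{D'}=\wt D-\frac32(|\gamma|-1)$, so the same count applies to it. For the last claim, apply the first to $\p_tD$.
\end{proof}

\begin{lem}\label{grad}
Let $f$ be a component of $U$.
\begin{enumerate}
\item[(a)] If $\wt D\le m-\frac32$, then $[D,\nab]f$ is of lower order.
\item[(b)] If $\wt D\le m-1$, then $[D,\nab]f\in\RR$.
\item[(c)] If $m-1<\wt D\le m$, then $[D,\nab_i]f+\nab_iD\eta\cdot\nab f+\sum_Z\nab_iZ\eta\cdot\nab D^Zf\in\RR$.
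\end{enumerate}
\end{lem}
\begin{proof}
In \eqref{comm}, the factor $\p D_0f$ is a block if $\wt{D_0}\le m-\frac32$. The factor $\p D_i\eta$ consists of blocks if $\wt{D_i}\le m-1$, since for $D_i=\p^\gamma$ this forces $|\gamma|\le s-1$. Only the terms displayed in (c) can violate these conditions. In case (a), the factors $D'U$ have weight at most $m-1$. Now apply Lemma \ref{count}.
\end{proof}

\subsection{A trace lemma}
\begin{lem}\label{trace}
If $\wt D\le m-1$, then $\int_{t_0}^{t_1}|Dv|_0^2\,dt\le C\bar M^2$.
\end{lem}
\begin{proof}
For $\wt D\le m-\frac32$ this is the usual trace theorem. If $\wt D=m-1$, then $D$ contains a letter $Z$, because $3\nmid m-1$. Write $Dv=Zf+h$ with $f=D^Zv$ and $h=[D^Z,Z]v$. Then $f,\p f,h,\p h,Zf,Z^2f\in\RR$. In the identity
\[
|Zf|_0^2=\|Zf\|_0^2+2\int_\Omega y_3\,Zf\cdot\p_3Zf\,dy
\]
we commute $\p_3$ with $Z$ and integrate $Z$ by parts. This gives
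\begin{equation}\label{tr}
|Xf|_0\le C\big(\|f\|_1+\|X^2f\|_0\big),\qquad \int_{t_0}^{t_1}|\p_tf|_0^2\,dt\lesssim\sup_{[t_0,t_1]}\big(\|f\|_1+\|\p_tf\|_0+\|\p_t^2f\|_0\big)^2 ,
\end{equation}
and the lemma follows.
\end{proof}

\section{Control of tangential derivatives}\label{s4}
For $W=(V,\BB,\Pi)$ define
\[
\LL W=S_0\p_tW+\big(\nab\Pi-\rho X\BB,\ -\rho XV,\ \dive V\big),\qquad S_0W\cdot W=\rho|V|^2+|\BB|^2+\frac{(\Pi-b\cdot\BB)^2}{\rho p'},
\]
where $S_0=S_0(U)$ is symmetric. The evolution equations for $U$ in \eqref{lag} amount to $\LL U=0$. Suppose that
\begin{equation}\label{lin}
\LL W=F\ \text{ in }\Omega,\qquad \Pi=a\psi,\quad\p_t\psi-V\cdot\NN=g\ \text{ on }\Gamma .
\end{equation}
Multiply by $JW$, and use $J\rho X=b_0\cdot\p$ and Piola's identity. We obtain
\begin{equation}\label{id}
\frac{d}{dt}\Big(\int_\Omega JS_0W\cdot W+\int_\Gamma a\psi^2\Big)=\int_\Omega\big(2JF+\p_t(JS_0)W\big)\cdot W+\int_\Gamma(2ag+\p_ta\,\psi)\psi .
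\end{equation}

\begin{prop}\label{tan}
For $D\in\mathcal T$, both $DU$ and $\psi=\NN\cdot D\eta|_\Gamma$ are controlled.
\end{prop}
\begin{proof}
Define $W=(V,\BB,\Pi)$ by
\[
V=Dv-D\eta\cdot\nab v-\sum_ZD^Zv\cdot\nab Z\eta,\qquad \BB=Db,\qquad\Pi=DQ-D\eta\cdot\nab Q .
\]
The factors $D\eta$ and $D^Zv$ have excess at most $s-1$, and $Z\nab U$ and $\nab^2U$ have excess at most $1$. Also $\p_tD\eta=Dv$ and $XD\eta=Dw+[X,D]\eta$. Hence $W-DU$ is of lower order, and $X(W-DU)\in\RR$.

\emph{Interior equation.} By Lemma \ref{grad}(b) and the momentum equation, $\nab D^ZQ=D^Z(\rho Xb-\rho\p_tv)$ modulo $\RR$, so $\nab D^ZQ\in\RR$. Lemma \ref{grad}(c) then gives $D\nab Q-\nab\Pi\in\RR$. Next, modulo $\RR$,
\[
\nab_iD\eta^j\,\nab_jv^i=\dive(D\eta\cdot\nab v),\qquad \nab_iZ\eta^j\,\nab_jD^Zv^i=\dive(D^Zv\cdot\nab Z\eta).
\]
So Lemma \ref{grad}(c) also gives $D\dive v-\dive V\in\RR$. The commutators $[D,S_0]\p_tU$, $[D,\rho]XU$ and $[D,X]U$ lie in $\RR$ by Lemma \ref{count}. Applying $D$ to $\LL U=0$, we conclude that $\LL W\in\RR$.

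\emph{Boundary equation.} All letters of $D$ are tangent to $\Gamma$, so $DQ=0$ and $\Pi=a\psi$ there. From $\p_t\NN^i=\NN^i\dive v-\NN^j\nab_iv^j$ we get \eqref{lin} with
\begin{equation}\label{g}
g=\psi\dive v+\sum_Z(D^Zv\cdot\nab Z\eta)\cdot\NN .
\end{equation}
Lemma \ref{trace} gives $\int|g|_0^2\,dt\le C\bar M^2$. Also $|\p_ta|\le C$, since $\p_tQ\in H^3$. The time integral of the right side of \eqref{id} is therefore at most $C(t_1-t_0)^{1/2}\bar M^2$. Thus $W$ and $\psi$ are controlled, and so is $DU$.
\end{proof}

\section{Control of normal derivatives}\label{s5}
\subsection{The vorticity system}
Let $\omega=\curl v$ and $\zeta=\curl b$. The momentum equation can be written $\nab p=\zeta\times b-\rho\p_tv$. Inserting it into $\curl w=\tau\zeta+\nab\tau\times b$ gives
\[
\curl w=\mathsf K\zeta-\frac{w\times\p_tv}{p'},\qquad \mathsf K=\tau I+\frac{|w|^2I-w\otimes w}{p'} .
\]
Take the curl of $\p_tv=Xb-\tau\nab Q$ and of $\p_tw=Xv$. As in \cite{WZ}, we find that
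\[
\p_t\omega-X\zeta\qquad\text{and}\qquad\mathsf K\p_t\zeta-X\omega-w\times\p_t^2v/p'
\]
are quadratic forms in $\nab U$ with coefficients depending on $U$. (We have used $\LL U=0$ to express $\p_tU$ by $\nab U$.) For $\wt D\le m-\frac32$, Lemma \ref{count} now yields
\begin{equation}\label{vort}
\p_tD\omega-XD\zeta\in\RR,\qquad \mathsf K\p_tD\zeta-XD\omega-\frac{w\times D\p_t^2v}{p'}\in\RR .
\end{equation}
Here the factors in $[D,\mathsf K]\p_t\zeta$ and $[D,w/p']\p_t^2v$ are blocks, because a letter of weight at least $1$ falls on the coefficient.

We use the following elementary estimate. Let $\mathsf k$ be symmetric and uniformly positive, with $\p_t\mathsf k$ bounded, and suppose $\p_tg-Xh=r_1$ and $\mathsf k\p_th-Xg=r_2$. Since $\int X(g\cdot h)\rho_0\,dy=0$, we have
\begin{equation}\label{string}
\|(g,h)(t)\|_0\le C_0\|(g,h)(t_0)\|_0+C\int_{t_0}^t\|(r_1,r_2,g,h)\|_0\,dt' .
\end{equation}
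By \eqref{vort} and \eqref{string}, $Z^\beta\omega$ and $Z^\beta\zeta$ are controlled for $|\beta|\le m-2$.

\subsection{Two spatial derivatives for three letters $Z$}
For a matrix $G$ with rows $G_i$, put $(\ax G)_l=\epsilon_{lij}G_{ij}$. If $G_i=\nab_if$, then $\ax G=\curl f$.

\begin{lem}\label{key}
Let $G,H$ be smooth matrix fields and let $z$ be a smooth vector field. Put
\[
F_i=\big(\p_tG_i-XH_i,\ \ \mathsf K\p_tH_i-XG_i-w\times\nab_iz\big),\qquad i=1,2,3 .
\]
Then
\[
\|(\ax G,\ax H)(t)\|_0\le C_0\|(G,H)(t_0)\|_0+C\int_{t_0}^t\|(F,G,H,Xz,\dive z)\|_0\,dt' .
\]
\end{lem}
\begin{proof}
The set $\{w=0\}=\{w_0=0\}$ does not depend on $t$ and consists of fixed points of the flow of $X$. Let $e$ be a constant unit vector on this set, and let $e=w/|w|$ elsewhere. Then $w=|w|e$ everywhere. Since $Zw=XZ\eta=w\cdot\nab Z\eta$, the field $e$ is $C^1$ in $t$ and along each field line, and $|Ze|\le|\nab Z\eta|\le C$. The identity $\int Xf\,\rho_0\,dy=0$ holds for every bounded measurable $f$ that is $C^1$ along field lines with $Xf$ bounded, because $\int f\rho_0\,dy$ is invariant under the flow. So \eqref{string} applies to expressions containing $e$.

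Let $\mathbf e_i$ be the coordinate vectors, and define
\[
G^{(1)}=\sum_ie_iG_i,\qquad G^{(2)}=(e\cdot G_i)_{i=1,2,3},\qquad G^{(3)}=\sum_i(e\times\mathbf e_i)\cdot G_i=e\cdot\ax G .
\]
Define $H^{(k)}$ in the same way. The matrix $\mathsf K$ acts as $\tau$ on $e$ and as $\tau+|w|^2/p'$ on $e^\perp$. Hence the pairs $(G^{(k)},H^{(k)})$ solve the system in \eqref{string} with $\mathsf k=\mathsf K$, $\mathsf k=\tau$ and $\mathsf k=\tau+|w|^2/p'$, respectively. The terms in which $Z$ falls on $e$ are $O(|G|+|H|)$. The three contractions of $w\times\nab_iz$ are
\[
w\times(e\cdot\nab)z=e\times Xz,\qquad e\cdot(w\times\nab_iz)=0,\qquad\sum_i(e\times\mathbf e_i)\cdot(w\times\nab_iz)=|w|\dive z-e\cdot Xz .
\]
So each pair obeys the stated bound. Finally, $e\cdot\ax G=G^{(3)}$ and $e\times\ax G=G^{(2)}-G^{(1)}$, and likewise for $H$.
\end{proof}

Let $\wt D\le m-3$, and take
\[
G_i=\nab_iD\omega,\qquad H_i=\nab_iD\zeta,\qquad z=D\p_t^2v/p' .
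\]
Multiplying \eqref{vort} for the word $\p_lD$ by $A^{li}$ shows that $F\in\RR$. Clearly $G,H,Xz\in\RR$. By Lemma \ref{grad}(b), $\dive D\p_t^2v=D\p_t^3\log\tau$ modulo $\RR$, so $\dive z\in\RR$ as well. Lemma \ref{key} gives:
\begin{equation}\label{cc}
\curl D\omega\ \text{ and }\ \curl D\zeta\ \text{ are controlled for }\wt D\le m-3 .
\end{equation}

\subsection{Recovery of all derivatives}
For $k\ge2$ and any $f$,
\begin{equation}\label{ell}
\|f\|_k\le C_0\Big(\|\Delta\p_3^{k-2}f\|_0+\sum_{|\alpha|\le k}\|\TP^\alpha f\|_0\Big).
\end{equation}
Indeed, the coefficient of $\p_3^2$ in $\Delta$ is bounded below, and the remaining terms of $\Delta\p_3^{k-2}f$ are bounded by $\|\TP f\|_{k-1}+\|f\|_{k-1}$. By Fourier series in $y'$ and interpolation in $y_3$, this sum is at most $\eps\|\p_3^kf\|_0+C_\eps\sum_{|\alpha|\le k}\|\TP^\alpha f\|_0$.

\begin{prop}\label{nor}
$\|Z^\beta U\|_k$ is controlled whenever $\frac32k+|\beta|\le m$.
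\end{prop}
\begin{proof}
Words of weight at most $m-1$ give terms of lower order. With Proposition \ref{tan}, this controls every word that does not contain $\p_3$, and it settles $k=0$. We argue by induction on $k$.

Let $D$ have $k-1$ spatial letters and $\wt D\le m-\frac32$. By \eqref{lag} and Lemmas \ref{count} and \ref{grad}(a), the following identities hold modulo terms of lower order:
\begin{gather*}
\nab DQ=\rho(DXb-D\p_tv),\qquad\dive Dv=-\frac{D\p_tQ-b\cdot D\p_tb}{\rho p'},\qquad\dive Db=0,\\
\curl Dv=D\omega,\qquad\curl Db=D\zeta .
\end{gather*}
The first line is controlled by the induction hypothesis. This settles $Q$.

Let $f$ be $Z^\beta v$ or $Z^\beta b$. If $k=1$, then $|\beta|\le m-2$, so $\curl f$ is controlled, and we use the pointwise bound $|\p_3f|\le C_0(|\dive f|+|\curl f|+|\TP f|)$. If $k\ge2$, write
\[
\Delta\p_3^{k-2}f=\nab\dive\p_3^{k-2}f-\curl\curl\p_3^{k-2}f .
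\]
Commuting the outer $\p_l$ with $\dive$ and $\curl$ costs $C_0\|f\|_{k-1}$. The identities above for $D=\p_l\p_3^{k-2}Z^\beta$, together with \eqref{cc}, then control both terms. Now apply \eqref{ell}.
\end{proof}

\section{A priori estimates and uniqueness}\label{s6}
\subsection{Proof of Theorem \ref{thmA}}
The norm $\|\eta-y\|_s$ is controlled by integration in time. With Propositions \ref{tan} and \ref{nor} we obtain
\begin{equation}\label{main}
\bar M\le C_0M_s(t_0)+C(t_1-t_0)^{1/4}\bar M .
\end{equation}
The time derivatives of $\p\eta$, $\p^2\eta$, $U$ and $\p U$ are bounded in $L^\infty$ by a multiple of $M_4$. So the bounds defining $K$ persist, with a fixed $K$, for a time that depends only on $\bar M$ and the initial bounds. A continuity argument in \eqref{main} with $t_0=0$ proves the first assertion.

For $s\ge6$, the constants in \eqref{main} depend only on $K$ and $M_{s-2}$. If these are bounded on an interval, then \eqref{main} can be iterated on subintervals of a fixed length, and $M_s$ is bounded too. Induction over $s=6,8,\dots$ proves the second assertion.\qed

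\subsection{Uniqueness}
\begin{lem}\label{diff}
Let $(\eta,U)$ and $(\bar\eta,\bar U)$ be solutions that are bounded in $L^\infty(0,T;H^4)$, with Jacobians bounded below, densities in a compact set, and $\bar a\ge c>0$. Put
\[
\xi=\eta-\bar\eta,\qquad W=(V,\BB,\Pi)=U-\bar U-\xi\cdot\bar\nab\bar U,\qquad\psi=\bar\NN\cdot\xi .
\]
Then $\|\xi\|_0+\|W\|_0+|\psi|_0\lesssim\|U_0-\bar U_0\|_0$ on $[0,T]$.
\end{lem}
\begin{proof}
Write $\LL=S_0(U)\p_t+S_i(U)\nab_i$. We have $\p_t\xi=V+\xi\cdot\bar\nab\bar v$ and $\nab_i=(\delta_{ij}-\nab_i\xi^j)\bar\nab_j$. Therefore $\LL U=0$ reads
\begin{equation}\label{dW}
-\LL W=S_0(U)\big(\p_t\bar U+V\cdot\bar\nab\bar U+\xi\cdot\bar\nab\p_t\bar U\big)+S_i(U)\big(\bar\nab_i\bar U+\xi^j\nab_i\bar\nab_j\bar U\big).
\end{equation}
Subtracting $\bar\LL\bar U=0$ gives $|\LL W|\lesssim|W|+|\xi|$. On $\Gamma$,
\begin{equation}\label{dpsi}
\Pi=\bar a\psi,\qquad\p_t\psi=V\cdot\bar\NN+\psi\,\bar\nab\cdot\bar v .
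\end{equation}
So \eqref{id} holds with $\bar a$ in place of $a$ and with $g=\psi\,\bar\nab\cdot\bar v+V\cdot(\bar\NN-\NN)$. Since $V$ is bounded in $H^3$ and $\xi$ in $H^4$, interpolation gives
\[
|V|_0\|\p\xi\|_{L^\infty}\lesssim\|V\|_0^{5/6}\|\xi\|_0^{3/8}\lesssim\|V\|_0+\|\xi\|_0 .
\]
Gronwall's inequality completes the proof.
\end{proof}

\section{Local existence and continuous dependence}\label{s7}
We import one existence result. By \cite[Theorems 1.2 and 1.5]{LZ}, every datum in $\DD^\infty$ has a local smooth solution. This solution can be continued as long as all its derivatives stay bounded and the sign condition, the Jacobian and the density do not degenerate. By Theorem \ref{thmA}, it therefore exists on $[0,T_1]$.

Let $U^n_0\in\DD^\infty$ approximate $U_0\in\XX^s$ as in the definition, and let $T\le T_1$. By Theorem \ref{thmA}, Lemma \ref{diff} and interpolation, $(\eta^n,U^n)$ converges in $C([0,T];C^2)$ and $\p_tU^n$ converges in $C([0,T];C^1)$. The limit is a solution, and it is unique by Lemma \ref{diff}. The derivatives $DU^n$ are formed with $X^n=w_0^n\cdot\p$. By induction on the number of letters, they converge to $DU$ as distributions. For $\wt D\le m-\frac32$ they converge in $C([0,T];L^2)$, by compactness.

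\begin{prop}\label{cauchy}
If $T$ is small in terms of the bounds in Theorem \ref{thmA}, then $\bE_s^n$ converges in $C([0,T];L^2)$.
\end{prop}
\begin{proof}
In the spirit of Kato \cite{Kato}, we use the stability of the linear problems. For a sequence $f^n$ put
\[
[f]=\limsup_{n,k\to\infty}\ \sup_{[0,T]}\|f^n-f^k\|_{L^2},\qquad d=[\bE_s]<\infty .
\]
Call $f$ \emph{good} if $[f]\le CT^{1/2}d$. It suffices to show that $\bE_s$ is good. By Lemma \ref{prod}, $[F]\le Cd$ for $F\in\RR$. Terms of lower order are good, since their initial values converge. The proof of Proposition \ref{nor} uses only linear inequalities whose coefficients converge uniformly. So it remains to show that the quantities estimated by \eqref{id}, \eqref{string} and Lemma \ref{key} are good.

\emph{Step 1: the vorticity.} Let $Y^n=(G^n,H^n,z^n)$ be as in the proof of \eqref{cc}. Let $\mathcal P^n$ be the first-order operator $(G,H,z)\mapsto(F,G,H,X^nz,\dive z)$ of Lemma \ref{key}. Let $Y$ be a weak limit point of $Y^n$, and let $\mathcal P$ be the limit operator. Since $\mathcal P^nY^n\in\RR$, weak lower semicontinuity gives
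\[
\limsup_n\|\mathcal P^nY^n-\mathcal PY\|_{L^2_{t,y}}\le CT^{1/2}d .
\]
Multiply the equation for $H$ by $\mathsf K^{-1}$, and mollify $Y$ in $y$ with a kernel shifted into $\Omega$. By Friedrichs' lemma we obtain $\tilde Y=(\tilde G,\tilde H,\tilde z)$, smooth in $y$ and with $\tilde G,\tilde H$ Lipschitz in $t$, such that
\[
\|\mathcal P\tilde Y-\mathcal PY\|_{L^2_{t,y}}+\|(\tilde G-G,\tilde H-H)(0)\|_0<\eps .
\]
Also $\mathcal P^n\tilde Y\to\mathcal P\tilde Y$. Apply Lemma \ref{key} for the $n$th solution to $Y^n-\tilde Y$. It shows that $(\ax G^n,\ax H^n)$ is eventually within $C(Td+\eps)$ of a fixed function, so it is good. The same argument with \eqref{string} shows that $Z^\beta(\omega,\zeta)$ is good.

\emph{Step 2: the boundary source.} We claim that \eqref{g} satisfies $\limsup_{n,k}\|g^n-g^k\|_{L^2((0,T)\times\Gamma)}\le Cd$. Decompose $D^Zv$ as in Lemma \ref{trace}. The usual trace theorem and the second inequality in \eqref{tr} apply directly to differences. This leaves the terms $X^nf^n$, where $f^n$ is a word of weight $m-2$ applied to $v^n$.

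Let $\mathcal A^n_\eps$ be the average over $[0,\eps]$ along the flow $\Phi^n$ of $X^n$. For fixed $\eps$, the sequence $X^n\mathcal A^n_\eps f^n=(f^n\circ\Phi^n_\eps-f^n)/\eps$ is bounded in $H^1$ and converges in $L^2$, so its traces converge. By \eqref{tr},
\[
|X^n(1-\mathcal A^n_\eps)f^n|_0\lesssim\|(1-\mathcal A_\eps^n)f^n\|_1+\|(1-\mathcal A^n_\eps)(X^n)^2f^n\|_0 .
\]
For large $n$, the functions $f^n$ and $(X^n)^2f^n$ are within $Cd+\eps'$ of fixed functions, in $H^1$ and $L^2$ respectively, for any $\eps'>0$. On these two spaces the operators $\mathcal A_\eps^n$ are uniformly bounded, and they tend strongly to the identity as $\eps\to0$, uniformly in $n$. The claim follows.

\emph{Step 3: the tangential unknowns.} In \eqref{lin} put
\[
\hat V^l=JA^{li}V_i,\qquad\hat\BB_l=J^{-1}\p_l\eta^i\BB_i,\qquad Y=(\hat V,\hat\BB,\Pi,a\psi)\in\mathbb L:=L^2(\Omega)^7\times L^2(\Gamma).
\]
The system becomes
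\begin{equation}\label{abs}
\MM^n\p_tY^n+\KK^nY^n=\mathbf F^n,\qquad\KK^nY=\big(\p\Pi-b_0^n\cdot\p\hat\BB,\ -b_0^n\cdot\p\hat V,\ \p\cdot\hat V,\ -\hat V\cdot N\big).
\end{equation}
The matrices $\MM^n$ are symmetric, uniformly positive and uniformly Lipschitz in $t$, and they converge uniformly to some $\MM$. The operators $\KK^n$ and their limit $\KK$ are skew-symmetric on the space $\mathbb D$ of smooth $Y$ whose last component is $\Pi|_\Gamma$. By Step 2, $\limsup_{n,k}\|\mathbf F^n-\mathbf F^k\|_{L^2(0,T;\mathbb L)}\le Cd$.

We first check that $\langle\KK^*Y,Y\rangle=0$ for every $Y$ in the domain of $\KK^*$, using conormal mollification as in Rauch \cite{Rauch}. Pull $Y$ back by the time-one flow of $h_1\p_1+h_2\p_2+h_3(1-y_3^2)\p_3$, treating $\hat V$ as a two-form and the other components as functions. Then average over $h$ against a mollifier of width $\eps$. Pull-backs intertwine the operators $\p\Pi$, $\p\cdot\hat V$ and $\hat V\cdot N$. The field $b_0\cdot\p$ is a combination, with Lipschitz coefficients, of the three commuting fields just used. By Friedrichs' lemma, the averages $Y_\eps$ tend to $Y$ in the graph norm of $\KK^*$.

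The derivatives $\TP Y_\eps$ and $(1-y_3^2)\p_3Y_\eps$ lie in $L^2$. Hence $\Pi_\eps,\hat V^3_\eps\in H^1$, and the weak formulation shows that the last component of $Y_\eps$ is the trace of $\Pi_\eps$. Green's formula gives $\langle\KK^*Y_\eps,Y_\eps\rangle=0$, and we let $\eps\to0$.

Next, the pairs $(\tilde Y(0),\MM\p_t\tilde Y+\KK\tilde Y)$, with $\tilde Y$ smooth and $\mathbb D$-valued, are dense in $\mathbb L\times L^2(0,T;\mathbb L)$. To see this, let $(Y_*,Y)$ be orthogonal to all of them, and extend $Y$ by zero for $t>T$. Then $\p_t(\MM Y)=\KK^*Y$ weakly for $t>0$. Mollify in $t$, pair with the mollified $Y$, and apply Friedrichs' lemma and Gronwall's inequality backwards in time. This gives $Y=0$, and then $Y_*=0$.

Now fix a large $k$ and choose $\tilde Y$ whose pair is within $\eps$ of $(Y^k(0),\mathbf F^k)$. Apply the energy estimate for \eqref{abs} to $Y^n-\tilde Y$. Letting $n\to\infty$, then $\eps\to0$ and $k\to\infty$, we get $[Y]\le CT^{1/2}d$. So $W$, $\psi$ and $DU$ are good.

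Altogether $d\le CT^{1/2}d$, and hence $d=0$ for small $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
The interior entries of $\lim\bE^n_s$ are distributional derivatives of $(\eta,U)$. The boundary entries are determined by the interior ones through the weak form of the first equation in \eqref{abs}. So the limit depends only on $U_0$, and it is continuous in $t$.

Let $U_0^n\to U_0$ in $\XX^s$. By Proposition \ref{cauchy}, choose smooth data whose energy vectors are within $1/n$ of $\bE_s^n$ in $C([0,T];L^2)$. These data approximate $U_0$ as in the definition of $\XX^s$, so Proposition \ref{cauchy} gives $\bE_s^n\to\bE_s$.

Finally, the entries of $\bE_s(0)$ are differential expressions in $U_0$, of order at most $m$ in $\Omega$ and at most $m-1$ on $\Gamma$. They depend continuously on $U_0\in H^m$. Lemma \ref{dense}(i) now gives the continuous inclusion $\DD^m\subset\XX^s$.
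\end{proof}

\section{Standard Sobolev spaces}\label{s8}
\subsection{Fields that vanish on the boundary: proof of Theorem \ref{thmC}(i)}
Here $b=\rho X\eta$ vanishes on $\Gamma$ for all time. We repeat the argument with the letters $\p_l$ and $\p_t$ only, all of weight $1$, and with $m=s$. The index of $DU$ is now the length of $D$, and Lemma \ref{prod} is unchanged. The total excess in Lemma \ref{count} is at most the length of $D$. For $D$ of length $s$, formula \eqref{comm} gives $[D,\nab_i]f+\nab_iD\eta\cdot\nab f\in\RR$. So Proposition \ref{tan} holds, with the sums over $Z$ omitted.

To replace Section \ref{s5}, let $\Box=\Delta-(p')^{-1}\p_t^2$. The divergence of the momentum equation gives $\Delta Q=\p_t^2\rho$ modulo quadratic forms in $\nab U$. Modulo such forms, therefore,
\[
\Box Q=-(p')^{-1}b\cdot\p_t^2b .
\]
Let $\mathsf D=\nab^\alpha\p_t^j\Box$ with $|\alpha|+j=s-2$. Then
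\[
\mathsf DQ=-(p')^{-1}b\cdot\nab^\alpha\p_t^{j+2}b+R,
\]
where each term of $R$ has $s$ derivatives in total and at most $s-1$ on any factor. Hence $R,\p R,\p_tR\in\RR$. The $\nab_i$ commute with each other and $[\p_t,\nab_i]=-\nab_iv\cdot\nab$, so $\LL\mathsf DU\in\RR$. Thus $W=\mathsf DU-(0,0,R)$ satisfies $\LL W\in\RR$ and $\Pi|_\Gamma=0$. Identity \eqref{id} with $\psi=0$ shows that $\mathsf DU$ is controlled.

We now control $\|\p_t^jU\|_{s-j}$ for $j=s-2,s-3,\dots,0$ in turn. First, $\|\p_t^{j+2}U\|_{s-j-2}$ is controlled. For $j=s-2$ it is a tangential norm. For smaller $j$, the equation $\LL U=0$ bounds it by $\|\p_t^{j+1}U\|_{s-j-1}$ and terms of lower order. With the bounds for $\mathsf DU$, this controls $\Delta\p_3^{s-j-2}\p_t^jU$, and \eqref{ell} applies. The remaining norm $\|\p_t^{s-1}U\|_1$ is recovered from $\LL U=0$.

So \eqref{main} and Theorem \ref{thmA} hold for the isotropic energy, whose entries at $t=0$ depend continuously on $U_0\in H^s$. Lemma \ref{dense}(i) provides smooth approximations with $b_0|_\Gamma=0$. Section \ref{s7} applies, and only Step 3 is needed. For the new unknowns $W$ one uses $\mathbb L=L^2(\Omega)^7$ and the condition $\Pi|_\Gamma=0$ in $\mathbb D$.\qed

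\subsection{Loss of regularity: proof of Theorem \ref{thmC}(ii)}
Let $(\bar\eta,\bar U)$ be the smooth solution with datum $\bar U_0$. All coefficients below belong to it, and we omit their bars. Fix $\sigma$ with $\max(r,5)<\sigma<\frac32s-\frac14$, and put
\[
\mu=\lam^{1/2-\sigma},\qquad \gamma=1+\frac{|b|^2}{\rho p'},\qquad c=\sqrt{\rho/\gamma},
\]
where $\lam\to\infty$.

\emph{Step 1: the data.} We may assume that $b_0\ne0$ at a point of $\{y_3=-1\}$. On this face, solve $\p_t\varphi+cX\varphi=0$ with a smooth initial value $\varphi_0$ such that $X\varphi_0\neq0$ at that point. Then $X\varphi\ne0$ on $[0,T]\times\overline{\mathcal O}$, for a small disc $\mathcal O$ and small $T$. Take a nonzero $\phi\in C_c^\infty(\mathcal O)$, and a cutoff $\chi$ equal to $1$ near $0$. Add
\[
\mu\,\phi(y')\,\chi(\lam(1+y_3))\cos(\lam\varphi_0)\,b_0
\]
to $\bar v_0$, and correct the result by Lemma \ref{dense}(ii). We obtain $U_0^\lam\in\DD^\infty$ with $\|U_0^\lam-\bar U_0\|_k\lesssim\lam^{k-\sigma}$ for $k\le2s$. In particular $U_0^\lam\to\bar U_0$ in $H^r$.

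\emph{Step 2: rescaling.} Suppose that, along a subsequence, the solutions are bounded in $L^\infty(0,T;H^s)$. After decreasing $T$, Lemma \ref{diff} applies. With its notation and by interpolation,
\[
|\psi|_0\lesssim\lam^{-\sigma},\qquad\|(W,\xi)\|_s\lesssim1,\qquad\|(W,\xi)\|_k\lesssim\lam^{3k/2-\sigma}\quad(0\le k\le s).
\]
Expand \eqref{dW} to first order. The terms linear in $\xi$ add up to $\xi\cdot\bar\nab(\bar\LL\bar U)=0$. Hence
\[
\bar\LL W=\mathcal CW+\mathcal Q,\qquad|\mathcal Q|\lesssim|(W,\xi)|^2+|\p(W,\xi)|^2,
\]
where the matrix $\mathcal C$ is smooth and independent of $\lam$. On $(-T,T)\times\mathcal O\times[0,1]$ define
\[
f^\sharp(t,y',z)=\mu^{-1}e^{-i\lam\varphi}\,\mathbf 1_{t>0}\,f(t,y',-1+\lam^{-3/2}z).
\]
All coefficients are extended smoothly to $t<0$. The bounds above give
\begin{equation}\label{resc}
\|W^\sharp\|_{L^2}\lesssim\lam^{1/4},\qquad\|\p_z^sW^\sharp\|_{L^2}\lesssim\lam^{\sigma+\frac14-\frac32s}\to0,\qquad\|\mathcal Q^\sharp\|_{L^1}+\|\mathcal Q^\sharp|_{z=0}\|_{L^1}\lesssim\lam^{4-\sigma}\to0 .
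\end{equation}
The initial value $W_0^\sharp$ is bounded, and $\p_z^2W_0^\sharp=O(\lam^{-1})$.

\emph{Step 3: the rescaled solution tends to zero.} Put $u_\parallel=b\cdot V$ and $q=\Pi-b\cdot\BB$, and let $\perp$ denote the component orthogonal to $b$. Write $\equiv$ for equality modulo smooth linear combinations of the components of $W$ and $\mathcal Q$. Splitting $\bar\LL W\equiv0$ into components gives
\begin{gather}
(\p_t+cX)(q+cu_\parallel)\equiv\gamma^{-1}\p_t\Pi,\label{e1}\\
\p_tV_\perp-X\BB_\perp\equiv-\tau\nab_\perp\Pi,\qquad\p_t\BB_\perp-\rho XV_\perp\equiv0,\label{e2}\\
\p_tu_\parallel+Xq\equiv0,\qquad\frac{\p_tq}{\rho p'}+\frac{\rho Xu_\parallel}{|b|^2}\equiv-\dive V_\perp .\label{e3}
\end{gather}
Here \eqref{e1} combines the first equation of \eqref{e3} with $\gamma\p_tq+\rho Xu_\parallel\equiv\p_t\Pi$.

Write $\approx$ when the difference tends to zero as a distribution on $\{0<z<1\}$. By \eqref{resc}, $\lam^{-1/2}W^\sharp\approx0$, and the same holds for its derivatives. Let $\mathsf P$ denote any differential operator in $\p_t$, $\TP$ and $z\p_z$ whose coefficients are smooth in $(t,y')$ and independent of $z$ and $\lam$. After rescaling, each coefficient differs from its value at $z=0$ by $O(\lam^{-3/2})$. Also $w_0^3\p_3$ becomes a multiple of $z\p_z$, up to $O(\lam^{-3/2})$.

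In \eqref{e1} the term of order $\lam$ on the left vanishes at $z=0$, by the choice of $\varphi$. Since $\p_t\varphi=-cX\varphi\ne0$, we get
\begin{equation}\label{pi}
\lam\Pi^\sharp\approx\mathsf PW^\sharp+\delta(t)\,\theta_1\cdot W_0^\sharp .
\end{equation}
Here and below the $\theta_i$ are smooth functions of $(t,y')$. In particular $\lam^{1/2}\Pi^\sharp\approx0$.

Divide the rescaled equations \eqref{e2} by $\lam^{1/2}$. Their left sides have determinant a nonzero multiple of $(\p_t\varphi)^2-\rho(X\varphi)^2=(c^2-\rho)(X\varphi)^2\neq0$. Hence
\[
\lam^{1/2}(V_\perp^\sharp,\BB^\sharp_\perp)\approx\theta_2\,\p_z(\lam\Pi^\sharp),\qquad (V_\perp^\sharp,\BB_\perp^\sharp)\approx0 .
\]
Divide the rescaled equations \eqref{e3} by $\lam$. The first gives $q^\sharp\approx cu_\parallel^\sharp$. The second then gives
\[
iX\varphi\Big(\frac{\rho}{|b|^2}-\frac{\rho}{\rho p'+|b|^2}\Big)u_\parallel^\sharp\approx-A^{3l}\p_z\big(\lam^{1/2}V^\sharp_{\perp}\big)_l .
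\]
The coefficient on the left is nonzero. Altogether, $W^\sharp\approx\theta_3\p_z^2(\lam\Pi^\sharp)$. Insert \eqref{pi}, and use $\p_z^2W_0^\sharp\to0$ and $\p_z^2(z\p_z)=(z\p_z+2)\p_z^2$. We obtain
\[
W^\sharp\approx\mathsf P\p_z^2W^\sharp .
\]
Iterating $s$ times gives $W^\sharp\approx\mathsf P\p_z^{2s}W^\sharp\approx0$, by \eqref{resc}. If we test $W^\sharp$ in $(t,y')$, we get functions of $z$ that tend to zero as distributions and whose $s$th derivatives tend to zero in $L^2$. They therefore tend to zero in $H^s(0,1)$. Thus $W^\sharp|_{z=0}\to0$ as a distribution on $(-T,T)\times\mathcal O$.

\emph{Step 4: the contradiction.} Equation \eqref{e1} contains only tangential derivatives at $z=0$, so we may restrict it there. On $\Gamma$ we have $\Pi_0=0$ and $\BB_0=0$, and the rescaled initial value of $u_\parallel$ is $|b_0|^2\phi\,e^{-i\lam\varphi_0}\cos(\lam\varphi_0)$. It tends weakly to $\frac12|b_0|^2\phi$. Hence, at $z=0$,
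\[
i\gamma^{-1}\p_t\varphi\,\lam\Pi^\sharp\longrightarrow-\tfrac12c\,|b_0|^2\phi\,\delta(t)\neq0 .
\]
On the other hand, $\psi(0)=0$ and $\psi^\sharp=O(\lam^{-1/2})$ in $L^2$. So \eqref{dpsi} gives
\[
i\lam\,\p_t\varphi\,\psi^\sharp=V^\sharp\cdot\NN-\p_t\psi^\sharp+\psi^\sharp\dive v\to0 .
\]
Therefore $\lam\Pi^\sharp=a\lam\psi^\sharp\to0$ at $z=0$, which is a contradiction.\qed

\appendix
\section{Construction of smooth compatible data}
The construction adapts the boundary correction of Rauch and Massey \cite{RM}. No smallness of $b_0$ is needed.

\begin{lem}\label{dense}
(i) For each integer $k\ge4$, $\DD^\infty$ is dense in $\DD^k$ for the $H^k$ norm. If $b_0|_\Gamma=0$, the approximations can be chosen with the same property.

(ii) Let $\bar U_0\in\DD^\infty$, $\sigma>5$ and $\mu=\lam^{1/2-\sigma}$. Let $f^\lam$ be a smooth vector field supported within $O(1/\lam)$ of $\Gamma$, with $|\p^lf^\lam|\lesssim_l\mu\lam^l$ for all $l$. For large $\lam$ there is $U_0^\lam\in\DD^\infty$, equal to $\bar U_0+(f^\lam,0,0)$ on $\Gamma$, such that
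\[
\|U^\lam_0-\bar U_0\|_l\lesssim\lam^{l-\sigma}\quad(l\le2s),\qquad|\p^l(U_0^\lam-\bar U_0)|\lesssim\mu\lam^l\quad(l\le2).
\]
\end{lem}
\begin{proof}
On $\Gamma$, where $b_0^3=0$, the equations at $t=0$ read
\[
\p_tv^3=-\tau\p_3Q+\cdots,\qquad\p_tQ=-(\rho p'+|b|^2)\p_3v^3+\cdots,
\]
and the omitted terms contain only tangential derivatives. By induction,
\[
Q_{(j)}=\gamma_j(U_0)\,\p_3^jf_j+\cdots\quad\text{on }\Gamma .
\]
Here $\gamma_j\ne0$, $f_j=Q_0$ for even $j$, and $f_j=v_0^3$ for odd $j$. The omitted terms involve only $\p_3^iU_0$ with $i<j$ and their tangential derivatives.

At step $j$ we subtract from $f_j$ a function whose $\p_3$-derivatives of order less than $j$ vanish on $\Gamma$, and whose $j$th equals $g_j=Q_{(j)}/\gamma_j$ there. This enforces the $j$th compatibility condition. It changes neither the earlier conditions nor $b_0$. Near the face $y_3=\pm1$, one such function is
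\begin{equation}\label{lift}
\frac{(y_3\mp1)^j}{j!}\,\chi\Big(\frac{y_3\mp1}{\eps_j}\Big)\,g_j(y'),
\end{equation}
where $\chi$ is a cutoff equal to $1$ near $0$. For smooth $g_j$, its $H^j$ norm tends to zero with $\eps_j$. So all the steps $j\ge k$ can be carried out with corrections whose sum converges in $C^\infty$ and is as small as we wish in $H^k$.

(i) Approximate $U_0$ in $H^k$ by smooth functions, and apply the Leray projection to the magnetic field. If $b_0|_\Gamma=0$, take instead the solution of the Stokes system with zero boundary values whose right side is a smooth approximation of $-\Delta b_0$. For $j<k$, use a bounded lifting from $H^{k-j-1/2}(\Gamma)$ to $H^k(\Omega)$ that preserves smoothness. The map $U_0\mapsto g_j$ is continuous from $H^k$ to $H^{k-j-1/2}(\Gamma)$, and it vanishes at the given datum. So these finitely many corrections tend to zero. Then carry out the steps $j\ge k$. The sign condition is open, so it persists.

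(ii) Step $0$ is not needed. For $1\le j\le2s$ use \eqref{lift} with $\eps_j=1/\lam$. Each monomial in $Q_{(j)}$ contains $j$ derivatives, and $Q_{(j)}$ vanishes on $\Gamma$ for $\bar U_0$. By induction, $|\TP^lg_j|\lesssim\mu\lam^{j+l}$. So these corrections obey the same bounds and support condition as $f^\lam$. Choose the remaining corrections with total $H^{2s}$ norm at most $\lam^{-\sigma}$. All corrections vanish on $\Gamma$, and none changes $\p_3Q_0$ there.
\end{proof}

\end{document}
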